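\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{Remark*}{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Eco}{E^{\mathrm{comp}}}

\title{\textbf{The Composant Relation up to Meager Sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kuratowski asked in 1932 whether, in every indecomposable continuum, a union of composants with the Baire property is meager or comeager. We show that the answer is negative even in the plane: there is a chainable indecomposable continuum in which a dense \(G_\delta\) set meets each composant at most once. We then determine all composant relations up to meager sets. They are exactly the hypersmooth equivalence relations with meager classes, and each of them occurs on a tree-like continuum whose composants are its arc components. Kuratowski's zero-one law does hold under the property of Kelley, but the continua satisfying the law do not form a Borel set.
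\end{abstract}

\section{Introduction}
Let \(X\) be an indecomposable continuum, that is, a nondegenerate continuum which is not the union of two proper subcontinua. It carries the two equivalence relations
\begin{align*}
E^A_X&=\{(x,y)\in X^2: x=y\text{ or some arc in \(X\) joins \(x\) to \(y\)}\},\\
\Eco_X&=\{(x,y)\in X^2:\text{some proper subcontinuum of \(X\) contains \(x\) and \(y\)}\},
\end{align*}
called the \textit{arc-connection relation} and the \textit{composant relation}. The classes of the second one are the \textit{composants} of \(X\). Each composant is a dense meager \(F_\sigma\) set.

The position of these relations under Borel reducibility has been studied in detail. Mazurkiewicz \cite{Maz} found a Cantor set meeting every composant at most once. After partial results of Cook \cite{Cook}, Rogers \cite{Rogers}, and D\k{e}bski and Tymchatyn \cite{DT} on transversals, Solecki \cite{Sol} proved that \(\Eco_X\) is always Borel bireducible with \(E_0\) or with \(E_1\). In particular, it has no Borel transversal. Hevessy, Uyar and Vejnar \cite{HUV}, building on work of Debs and Saint Raymond \cite{DSR}, reduced the arc-connection relation of every planar Polish space to \(E_0\). They also considered the \textit{continuum-connection relation} \(E^C_Z\) of lying in a common continuum in \(Z\), and reduced it to \(E_1\) for locally compact Polish \(Z\). The examples showing that these two bounds are sharp come from composants.

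Borel reducibility does not record how the classes are distributed in the space. In 1932, Kuratowski \cite{Kur} showed that in the Knaster continuum every union of composants with the Baire property is meager or comeager, and he asked whether this zero-one law holds in every indecomposable continuum. In current terminology: is \(\Eco_X\) always generically ergodic? Krasinkiewicz and Emeryk later gave positive answers for further special continua; for background on composant problems see \cite{Sol,SolSurvey}. Solecki \cite{Sol} proved a measure-theoretic counterpart in full generality: some Borel probability measure vanishes on each composant and takes only the values \(0\) and \(1\) on Borel unions of composants. To our knowledge, the original question has remained open.

We answer it in the negative (Theorem~\ref{thm:plane}).
\begin{quote}\itshape
There is an indecomposable chainable continuum in the plane in which some dense \(G_\delta\) set meets every composant in at most one point.
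\end{quote}
In this continuum \textit{every} set with the Baire property is a union of composants up to a meager set. Our main theorem then describes everything that can happen (Theorem~\ref{thm:main}).
\begin{quote}\itshape
Up to homeomorphisms between dense \(G_\delta\) sets, the composant relations of indecomposable continua are exactly the hypersmooth equivalence relations with meager classes on nonempty Polish spaces.
\end{quote}
So the two known restrictions on composant relations are the only ones that Baire category can detect. In both constructions the composants are the arc components, and the results apply to \(E^A_X\) as well. Table~\ref{table} also lists two complementary results.

\begin{table}[ht]
\centering
\caption{Kuratowski's Zero-One Law for Indecomposable Continua}
\label{table}
\smallskip
{\small\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Class & Behaviour of \(\Eco_X\) up to meager sets & \\
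\hline\hline
chainable, hence planar & can be the equality relation & Theorem~\ref{thm:plane}\\
\hline
tree-like, or arbitrary & any hypersmooth relation with meager classes & Theorem~\ref{thm:main}\\
\hline
property of Kelley & the law holds & Proposition~\ref{prop:kelley}\\
\hline
tree-like & the law is not a Borel property of \(X\) & Theorem~\ref{thm:nonborel}\\
\hline
\end{tabular}}
\end{table}

Our model is the Lelek fan \cite{Lelek}, in which a generic point is the tip of its leg. We combine this phenomenon with the repeated doubling familiar from the Knaster continuum. Creating a dense set of tips requires folds everywhere, and uncontrolled folds produce complicated subcontinua with many tips, as in the pseudo-arc. We avoid this by making each new tip return to a root through a nested sequence of finite sets, with a bound on each step that survives all later folds. For the main theorem we also label the edges of the approximating trees by clopen subsets of a zero-dimensional space. This is in the spirit of the presentation of the pseudo-arc by Irwin and Solecki \cite{IS}, although we use no Fra\"iss\'e theory.

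\section{Preliminaries}
This section fixes terminology and proves a criterion for indecomposability that serves both constructions.

\subsection{Equivalence Relations and Baire Category}
Our references for descriptive set theory are \cite{Gao,Kechris}. A Borel equivalence relation is \textit{smooth} if it is the kernel \(\{(x,y):g(x)=g(y)\}\) of a Borel map \(g\) into \(2^\N\). It is \textit{hypersmooth} if it is the union of an increasing sequence of smooth relations. The relations \(E_0\) and \(E_1\) are eventual equality on \(2^\N\) and on \((2^\N)^\N\). Writing \(\leq_B\) for Borel reducibility, \(F\) is hypersmooth if and only if \(F\leq_B E_1\). A set is \textit{\(F\)-invariant} if it is a union of \(F\)-classes.

\begin{Definition}
Let \(E\) and \(F\) be Borel equivalence relations on Polish spaces \(X\) and \(Y\). The relation \(E\) is \textit{generically ergodic} if every \(E\)-invariant set with the Baire property is meager or comeager. The relations are \textit{generically isomorphic} if there are dense \(G_\delta\) sets \(X'\subset X\), \(Y'\subset Y\) and a homeomorphism \(Y'\to X'\) carrying \(F|_{Y'}\) onto \(E|_{X'}\).
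\end{Definition}

\begin{Lemma}\label{lem:invariance}
Generic isomorphism preserves generic ergodicity.
\end{Lemma}
\begin{proof}
Let \(G\subset X\) be a dense \(G_\delta\) set. If \(E|_G\) is generically ergodic, so is \(E\). Conversely, suppose that \(A\subset G\) is \(E|_G\)-invariant, has the Baire property, and is neither meager nor comeager. The \(E\)-saturation of a nonmeager Borel subset of \(A\) is analytic, so it has the Baire property. It is nonmeager and misses the nonmeager set \(G\setminus A\).
\end{proof}

\subsection{Continuum Theory}
A \textit{continuum} is a nonempty compact connected metrizable space. The hyperspace of subcontinua of \(X\) is denoted by \(\mathcal C(X)\). Inverse limits of arcs are called \textit{chainable}, and inverse limits of trees are called \textit{tree-like}. Tree-like continua have dimension at most one and so embed in \(\R^3\). A chainable continuum embeds in the plane, and each of its nondegenerate subcontinua is irreducible between some two points; see \cite[Chapter XII]{Nadler}. Consequently, its nondegenerate arcwise connected subcontinua are arcs.

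\begin{Theorem}[Solecki \cite{Sol}]\label{thm:solecki}
For every indecomposable continuum \(X\), the relation \(\Eco_X\) is Borel bireducible with \(E_0\) or with \(E_1\). In particular, it is Borel and hypersmooth.
\end{Theorem}

\subsection{Inverse Limits of Metric Trees}
A \textit{tree} is a finite connected acyclic graph with at least one edge, regarded as a continuum. Its edges are closed arcs with prescribed positive lengths, and \(d\) is the resulting path metric. We write \(e^\circ\) for an edge \(e\) without its ends and \([s,t]\) for the segment between two points. A \textit{subtree} is a nonempty connected union of edges.

A \textit{rooted system} consists of trees \(T_n\), vertices \(o_n\in T_n\), and \(1\)-Lipschitz surjections \(f_n:T_{n+1}\to T_n\) with \(f_n(o_{n+1})=o_n\), for \(n\geq1\). Let \(f^n_j:T_n\to T_j\) be the composite bonding map and put
\[
Z^n_j=(f^n_j)^{-1}(o_j),\qquad\text{so that}\qquad Z^n_1\supset Z^n_2\supset\dots\supset Z^n_n=\{o_n\}.
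\]
A \textit{\(j\)-gap} of \(T_n\) is a component of \(T_n\setminus Z^n_j\).

Let \(X\) be the inverse limit and \(o=(o_n)\in X\). For \(x\in X\) and \(K\subset X\), let \(x_n\) and \(K_n\) be the projections to \(T_n\). If \(K\) is closed, then \(K=\{x:x_n\in K_n\text{ for all }n\}\). Define
\[
\rho(x,y)=\lim_n d(x_n,y_n),\qquad \ell(K)=\lim_n\diam K_n .
\]
Both sequences are nondecreasing, and their limits may be infinite.

\begin{Lemma}\label{lem:dense}
Let \(A\subset K\subset X\). Suppose that for every \(\varepsilon>0\) the set \(A_n\) is \(\varepsilon\)-dense in \(K_n\) for infinitely many \(n\). Then \(A\) is dense in \(K\).
\end{Lemma}
\begin{proof}
The bonding maps are \(1\)-Lipschitz, so \(A_m\) is dense in \(K_m\) for every \(m\). The sets \(\{x:x_m\in U\}\), with \(m\geq 1\) and \(U\subset T_m\) open, form a base of \(X\).
\end{proof}

\begin{Proposition}\label{prop:criterion}
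Suppose that a rooted system has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(\diam T_n\to\infty\).
\item For each \(j\) there is \(C_j<\infty\) bounding the diameters of the \(j\)-gaps of all \(T_n\), \(n\geq j\).
\item There are \(\varepsilon_n\to0\) such that, for \(n\geq2\), every arc from \(o_{n+1}\) to another point of \(Z^{n+1}_n\) has an \(\varepsilon_n\)-dense image in \(T_{n-1}\).
\end{enumerate}
Then \(X\) is indecomposable, every proper subcontinuum \(K\) is arcwise connected and has \(\ell(K)<\infty\), and
\[
\Eco_X=E^A_X=\{(x,y):\rho(x,y)<\infty\}.
\]
\end{Proposition}
\begin{proof}
Let \(K\) be a proper subcontinuum. We claim that for some \(j\),
\begin{equation}\label{eq:avoid}
K_n\cap Z^n_j\subset\{o_n\}\qquad\text{for all }n\geq j.
\end{equation}
If \(o\notin K\), choose \(j\) with \(o_j\notin K_j\); then these intersections are empty. Suppose that \(o\in K\). By (c) and Lemma~\ref{lem:dense}, there is \(j\) such that \(K_{n+1}\cap Z^{n+1}_n=\{o_{n+1}\}\) for all \(n\geq j\). Now \eqref{eq:avoid} follows by induction on \(n\). Indeed, if it holds for \(n\), then \(f_n\) sends any point of \(K_{n+1}\cap Z^{n+1}_j\) to \(o_n\), so that point is \(o_{n+1}\).

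By \eqref{eq:avoid}, an arc in \(K_n\) meets \(Z^n_j\) at most once. Hence \(\ell(K)\leq2C_j\). Since \(\ell(X)=\infty\), and \(\ell(A\cup B)\leq\ell(A)+\ell(B)\) whenever \(A\) meets \(B\), the continuum \(X\) is indecomposable.

Next let \(r=\rho(x,y)<\infty\), and let \(\gamma_n:[0,1]\to T_n\) traverse \([x_n,y_n]\) at constant speed. All the maps \(f^n_m\circ\gamma_n\) are \(r\)-Lipschitz. By the Arzel\`a--Ascoli theorem and a diagonal argument, along one subsequence of \(n\) they converge, for every \(m\), to an \(r\)-Lipschitz map \(\beta_m\). These maps satisfy \(f_m\circ\beta_{m+1}=\beta_m\), so they define a path from \(x\) to \(y\) in \(X\). If a subcontinuum \(K\) contains \(x\) and \(y\), then \([x_n,y_n]\subset K_n\) for all \(n\). Thus each \(\beta_m\) takes values in \(K_m\), and the path lies in \(K\).

It follows that proper subcontinua are arcwise connected and that \(\Eco_X\subset\{\rho<\infty\}\subset E^A_X\). Finally, \(E^A_X\subset\Eco_X\) because \(X\) is not an arc.
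\end{proof}

\section{Composants in the Plane}
Here we construct the planar counterexample. We define recursively a rooted system with \(T_n=[0,L_n]\), \(o_n=0\) and \(L_1=1\). In this section we also put \(Z^n_0=T_n\).

Suppose that the system is defined up to \(T_n\). Given \(u\in T_n\setminus\{0\}\), put \(u_0=u\), and for \(0\leq i<n\) let \(u_{i+1}\) be a point of \(Z^n_{i+1}\) nearest to \(u_i\). Thus \(u_n=0\). The \textit{excursion to \(u\)} is the unit-speed loop that runs straight from each point of the list
\[
u_n,\ u_{n-1},\ \dots,\ u_1,\ u_0,\ u_1,\ \dots,\ u_{n-1},\ u_n
\]
to the next. Choose a finite set \(Q_n\subset T_n\setminus\{0\}\) which is \(2^{-n}\)-dense in \(T_n\). Let
\[
f_n:[0,L_{n+1}]\to T_n
\]
be the unit-speed path that first runs from \(0\) to \(L_n\) and back, and then makes one excursion to each point of \(Q_n\).

Let \(M_{n+1}\) be the set of midpoints of the time intervals of these excursions. Then \(f_n(M_{n+1})=Q_n\). On each such interval \(f_n\) is symmetric about the midpoint, and both ends of the interval belong to \(Z^{n+1}_n\).

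The choice of nearest points gives the following bound, which does not depend on \(n\).

\begin{Lemma}\label{lem:return}
For \(0\leq j<n\), every point of \(Z^n_j\) is within distance \(L_{j+1}\) of \(Z^n_{j+1}\).
\end{Lemma}
\begin{proof}
Fix \(j\). The case \(n=j+1\) is trivial. Assume the statement for some \(n>j\), let \(t\in Z^{n+1}_j\), and put \(s=f_n(t)\in Z^n_j\).

The construction divides \(T_{n+1}\) into intervals, which we call legs. Each leg is mapped isometrically onto \(T_n\) or onto a possibly degenerate segment \([u_i,u_{i+1}]\). Since \(Z^{n+1}_{j+1}=f_n^{-1}(Z^n_{j+1})\), it suffices to find a leg containing \(t\) whose image contains a point of \(Z^n_{j+1}\) within distance \(L_{j+1}\) of \(s\).

Take any leg containing \(t\). If its image is \(T_n\), the inductive hypothesis applies. Otherwise its image is some \([u_i,u_{i+1}]\).
\begin{itemize}
\item If \(i>j\), both ends of this segment lie in \(Z^n_{j+1}\). So the segment contains a point of \(Z^n_{j+1}\) nearest to \(s\), and the inductive hypothesis applies.
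\item If \(i=j\), the segment contains \(u_{j+1}\). Its length is at most \(L_{j+1}\), by the inductive hypothesis at \(u_j\).
\item If \(i<j\), then \(s\in Z^n_{i+1}\), so \(s=u_{i+1}\) by the choice of \(u_{i+1}\). As \(s\in Z^n_j\), we get \(u_{i+1}=\dots=u_j\). The intervening legs are therefore degenerate, and \(t\) also lies in a leg with image \([u_j,u_{j+1}]\). This is the previous case.\qedhere
\end{itemize}
\end{proof}

\begin{Theorem}\label{thm:plane}
There is an indecomposable chainable continuum \(X\subset\R^2\) such that every nondegenerate proper subcontinuum of \(X\) is an arc and some dense \(G_\delta\) set \(G\subset X\) meets each composant in at most one point.
\end{Theorem}
\begin{proof}
Let \(X\) be the limit of the system above. We check the hypotheses of Proposition~\ref{prop:criterion}. Condition (a) holds as \(L_{n+1}\geq2L_n\). By Lemma~\ref{lem:return}, every point of \(T_n\) is within distance \(L_1+\dots+L_j\) of \(Z^n_j\), which gives (b). The first positive zero of \(f_n\) is \(2L_n\), and \(f_n([0,2L_n])=T_n\), which gives (c). So \(X\) is indecomposable. Since it is chainable, it embeds in the plane and its nondegenerate proper subcontinua are arcs.

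Let \(G\) be the set of points \(x\) outside the composant of \(o\) such that
\begin{equation}\label{eq:tip}
\dist(x_{n+1},M_{n+1})<2^{-n}
\end{equation}
for infinitely many \(n\). For each \(m\), the points satisfying \eqref{eq:tip} for some \(n\geq m\) form an open set. This set is dense by Lemma~\ref{lem:dense}, because its projection to \(T_n\) contains \(Q_n\) for all \(n\geq m\). The composant of \(o\) is a meager \(F_\sigma\) set. Hence \(G\) is a dense \(G_\delta\) set.

We claim that each \(x\in G\) is an end point of every arc \(K\subset X\) containing it. Since \(o\notin K\), the interval \(K_{n+1}\) misses \(Z^{n+1}_n\) for all large \(n\). Since \(\ell(K)<\infty\), the numbers
\[
\delta_n=2^{-n}+\diam K_{n+1}-\diam K_n
\]
tend to zero. Take a large \(n\) satisfying \eqref{eq:tip}, with witness \(c\in M_{n+1}\). If \(c\notin K_{n+1}\), then an end of \(K_{n+1}\) lies between \(x_{n+1}\) and \(c\). If \(c\in K_{n+1}\), write \(K_{n+1}=[c-\alpha,c+\beta]\). This interval lies inside the time interval of the excursion centred at \(c\). By symmetry \(\diam K_n\leq\max(\alpha,\beta)\), so
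\[
\min(\alpha,\beta)\leq\diam K_{n+1}-\diam K_n .
\]
In both cases \(x_{n+1}\) is within distance \(\delta_n\) of an end of \(K_{n+1}\).

Suppose that \(x\) cuts \(K\) into two proper subarcs \(A\) and \(B\). The intervals \(A_{n+1}\) and \(B_{n+1}\) both contain \(x_{n+1}\), and one of them contains the other end of \(K_{n+1}\). That one is \(\delta_n\)-dense in \(K_{n+1}\). This happens for infinitely many \(n\), so Lemma~\ref{lem:dense} gives \(A=K\) or \(B=K\). The contradiction proves the claim.

Finally, suppose that distinct points \(x,y\in G\) lie in one composant, and let \(A\) be an arc from \(x\) to \(y\). The composant is dense, so it contains a point \(z\notin A\). The union of \(A\) with an arc from \(x\) to \(z\) is a proper subcontinuum, and hence an arc \(K\). By the claim, \(x\) and \(y\) are its two ends. Therefore \(K=A\), contrary to the choice of \(z\).
\end{proof}

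\begin{Corollary}
In the continuum of Theorem~\ref{thm:plane}, every set with the Baire property differs by a meager set from a Borel union of composants. In particular, \(\Eco_X=E^A_X\) is not generically ergodic.
\end{Corollary}
\begin{proof}
It is enough to consider an open set \(U\). The first projection is injective on the Borel set \(\{(x,y)\in\Eco_X:y\in U\cap G\}\). By the Lusin--Souslin theorem its image is Borel. This image is a union of composants and agrees with \(U\) on \(G\). For the last statement take \(U\) nonempty and not dense.
\end{proof}

\begin{Remark*}
By Theorem~\ref{thm:solecki} and the planar bound of \cite{HUV}, this relation is Borel bireducible with \(E_0\). Nevertheless, it has the transversal \(G\) on a comeager invariant Borel set. Thus Solecki's theorem on the nonexistence of Borel transversals does not survive the removal of a meager union of composants.
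\end{Remark*}

\section{Composants of Tree-like Continua}
We now prove the main result.

\begin{Theorem}\label{thm:main}
For a Borel equivalence relation \(F\) on a nonempty Polish space \(Y\), the following are equivalent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \(F\) is generically isomorphic to \(\Eco_X\) for some indecomposable continuum \(X\).
\item \(F\) is generically isomorphic to \(\Eco_X=E^A_X\) for some indecomposable tree-like continuum \(X\subset\R^3\) whose proper subcontinua are all arcwise connected.
\item Every \(F\)-class is meager, and \(F\) is hypersmooth on some dense \(G_\delta\) set.
\end{enumerate}
\end{Theorem}

Clearly (2) implies (1). Theorem~\ref{thm:solecki} and the meagerness of composants show that (1) implies (3). Assume (3) from now on. Borel maps are continuous on dense \(G_\delta\) sets, and we can discard the boundaries of the members of a countable base. After shrinking \(Y\), we may therefore assume the following.
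\begin{itemize}
\item[\((*)\)] The space \(Y\) is a nonempty zero-dimensional Polish space, and \(F\) is the union of relations \(F_1\subset F_2\subset\cdots\). Each \(F_j\) is the kernel of a continuous map \(g_j:Y\to2^\N\) and has nowhere dense classes.
\end{itemize}
In particular, \(Y\) has no isolated points. Fix a base \((B_n)_{n\geq1}\) of clopen sets.

\begin{Lemma}\label{lem:split}
Let \(U_1,\dots,U_k\subset Y\) be nonempty open sets and \(m,n\geq1\). Then \(Y\) can be partitioned into \(m\) clopen \(F_n\)-invariant sets, each meeting every \(U_i\).
\end{Lemma}
\begin{proof}
Each \(g_n(U_i)\) is infinite. Choose \(m\) points in each of these sets, with all \(km\) points distinct. Partition \(2^\N\) into \(m\) clopen sets, each containing one chosen point for each \(i\), and take preimages under \(g_n\).
\end{proof}

\subsection{Stages}
The continuum will be a limit of trees whose edges are labelled by subsets of \(Y\). Each edge has a \(j\)th shadow, which is a subtree of bounded diameter containing everything that must stay close to the edge on account of \(F_j\).

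\begin{Definition}
An \textit{\(n\)-stage} is a tree \(T\) with the following data:
\begin{itemize}
\item a partition of \(Y\) into nonempty clopen \textit{labels} \([e]\), indexed by the edges;
\item sets of vertices \(Z_1\supset\dots\supset Z_n\), where \(Z_n\) consists of one vertex, the \textit{root};
\item for each edge \(e\), subtrees \(S_1(e)\subset\dots\subset S_n(e)\) containing \(e\), its \textit{shadows};
\item positive constants \(r_0,\dots,r_{n-1}\).
\end{itemize}
The label \([S]\) of a subtree is the union of the labels of its edges. A \textit{\(j\)-gap} is a component of \(T\setminus Z_j\), and its edges are those whose interiors it contains. For every edge \(e\) and \(1\leq j\leq n\) we require:
\begin{enumerate}[label=(S\arabic*)]
\item if \(a\) is an edge of \(S_j(e)\), then \(S_j(a)\subset S_j(e)\);
\item \([S_j(e)]\) is \(F_j\)-invariant;
\item \(S_j(e)\cap Z_j\) consists of a single vertex \(b_j(e)\);
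\item \(d(t,b_1(e))\leq r_0\) for all \(t\in e\), and \(d(b_j(e),b_{j+1}(e))\leq r_j\) if \(j<n\);
\item \(b_j\) takes at most two values on the edges of any one \(j\)-gap.
\end{enumerate}
For \(y\in[e]\), put \(D_j(y)=[S_j(e)]\).
\end{Definition}

By (S1) and (S3), the function \(b_j\) is constant on the edges of \(S_j(e)\). By (S4), each edge \(a\) lies in the closed ball of radius \(R_j=r_0+\dots+r_{j-1}\) about \(b_j(a)\). A \(j\)-gap \(\Gamma\) is a connected set covered by two such balls. Hence
\begin{equation}\label{eq:bounds}
\diam S_j(e)\leq2R_j,\qquad\diam\Gamma\leq4R_j .
\end{equation}

\begin{Definition}
Let \(T\) be an \(n\)-stage and let \(T'\) be an \(n'\)-stage, \(n'\geq n\), with the same constants \(r_0,\dots,r_{n-1}\). Mark the data of \(T'\) by primes. A \textit{refinement} is a continuous surjection \(f:T'\to T\) which maps each edge \(a\) isometrically into an edge \(\bar a\) and satisfies
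\[
[a]'\subset[\bar a],\qquad Z'_j=f^{-1}(Z_j),\qquad f(S'_j(a))\subset S_j(\bar a)\qquad(j\leq n).
\]
We call \(T'\) an \textit{extension} of \(T\) if moreover \(n'=n\), \(T\) is a subtree of \(T'\), and \(f\) is the identity on \(T\).
\end{Definition}

Refinements are closed under composition. They are \(1\)-Lipschitz, preserve roots, and map \(j\)-gaps into \(j\)-gaps for \(j\leq n\). They also satisfy
\begin{equation}\label{eq:decrease}
D'_j(y)\subset D_j(y)\qquad(y\in Y,\ j\leq n).
\end{equation}

We need three operations on stages. The first makes the shadows distinguish \(F_j\)-classes. Write \(g_j(y)|n\) for the first \(n\) digits of \(g_j(y)\).

\begin{Lemma}\label{lem:hair}
For every \(n\)-stage \(T\) there are an extension \(T'\) and a clopen set \(H\) meeting every label of \(T\) such that, for \(j\leq n\) and \(y\in Y\),
\[
z\in H\cap D'_j(y)\quad\Longrightarrow\quad g_j(z)|n=g_j(y)|n .
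\]
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:split}, choose a clopen \(F_n\)-invariant set \(H\) such that both \(H\) and its complement meet every label. Put \(\sigma(y)=(g_1(y)|n,\dots,g_n(y)|n)\). For each edge \(e\) and each value \(s=(s_1,\dots,s_n)\) of \(\sigma\) on \([e]\cap H\), attach a copy \(e^s\) of \(e\) at the end of \(e\) nearer to \(b_1(e)\). Let \(f\) fix \(T\) and fold each \(e^s\) onto \(e\). Define
\begin{align*}
[e]'&=[e]\setminus H,& S'_j(e)&=S_j(e),\\
[e^s]'&=[e]\cap H\cap\sigma^{-1}(s),& S'_j(e^s)&=S_j(e)\cup\bigcup a^t,
\end{align*}
where the union is over the new edges \(a^t\) with \(a\subset S_j(e)\) and \(t_i=s_i\) for \(j\leq i\leq n\).

The new shadows are subtrees, increase with \(j\), and satisfy (S1). Their labels are Boolean combinations of \([S_j(e)]\), \(H\), and the sets \(\{y:g_i(y)|n=s_i\}\) for \(i\geq j\). All of these are \(F_j\)-invariant, so (S2) holds.

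As \(e\cap Z_1\subset\{b_1(e)\}\), no new point is mapped into \(Z_1\). Thus \(Z'_j=f^{-1}(Z_j)\) equals \(Z_j\), and (S3) holds with \(b'_j(a)=b_j(\bar a)\). This gives (S5), since gaps are mapped into gaps. It also gives (S4), because a point of \(e^s\) and its image in \(e\) are equally far from \(b_1(e)\).

If \(y\notin H\), then \(D'_j(y)\) misses \(H\). If \(y\in[e^s]'\), then every point of \(H\cap D'_j(y)\) lies in some \([a^t]'\) with \(t_j=s_j\). This proves the implication.
\end{proof}

Call an edge \(e\) \textit{\(j\)-exposed} if every edge of the \(j\)-gap containing \(e^\circ\) belongs to \(S_j(e)\). The second operation provides such edges.

\begin{Lemma}\label{lem:expose}
Every \(n\)-stage \(T\) has an extension in which each edge of \(T\) is the image of an edge that is \(j\)-exposed for all \(j\leq n\).
\end{Lemma}
\begin{proof}
We first treat one edge \(e\) and one index \(k\leq n\). Put \(S=S_k(e)\) and \(b=b_k(e)\). Take an isometric copy \(S^*\) of \(S\), with stars denoting copies, and attach it to \(T\) by identifying \(b^*\) with \(b\). Call the result \(T'\). Let \(f\) fix \(T\) and send \(t^*\) to \(t\), and put \(Z'_j=f^{-1}(Z_j)\).

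Choose a clopen \(F_n\)-invariant set \(A\) such that both \(A\) and its complement meet every label. For edges \(a\) of \(S\), put \([a^*]'=[a]\cap A\) and \([a]'=[a]\setminus A\). The other labels are unchanged. The shadows are defined in two ways.

\smallskip\noindent\textit{Indices \(j\leq k\).} Put \(S'_j(a)=S_j(a)\) for edges of \(T\), and \(S'_j(a^*)=S_j(a)^*\) for edges of \(S\). The latter makes sense because \(S_j(a)\subset S_k(a)\subset S\). Conditions (S1) and (S3) are inherited, with \(b'_j(a)=b_j(a)\) and \(b'_j(a^*)=b_j(a)^*\). The labels of these two shadows are
\[
[S_j(a)]\setminus(A\cap[S])\qquad\text{and}\qquad[S_j(a)]\cap A .
\]
They are \(F_j\)-invariant, since \([S]\) is \(F_k\)-invariant. As \(b\in Z_j\), a \(j\)-gap of \(T'\) is either a \(j\)-gap of \(T\) or the copy in \(S^*\) of a part of one. This gives (S5).

\smallskip\noindent\textit{Indices \(j>k\).} Let \(S'_j(a)\) be the union of all edges of \(T'\) mapped into \(S_j(\bar a)\). This set is connected. Indeed, if it contains \(c^*\), then \(S_k(c)\subset S\cap S_j(\bar a)\) and \(b\in S_k(c)\), so \(S_k(c)^*\) joins \(c^*\) to \(S_j(\bar a)\) inside it. Condition (S1) is inherited, and (S2) holds because \([S'_j(a)]'=[S_j(\bar a)]\). Since \(S\cap Z_j\subset\{b\}\), we have \(Z'_j=Z_j\), and (S3) holds with \(b'_j(a)=b_j(\bar a)\). As gaps are mapped into gaps, (S5) follows.

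\smallskip
The new shadows increase with \(j\). For a new edge \(a^*\), the vertices \(b'_j(a^*)\) are
\[
b_1(a)^*,\ \dots,\ b_k(a)^*=b=b_k(a),\ b_{k+1}(a),\ \dots,\ b_n(a).
\]
Thus all distances in (S4) are the same as for \(a\), and \(T'\) is an extension of \(T\).

The descriptions of shadows and gaps show, in both cases, that an edge \(a\) of \(T'\) is \(j\)-exposed whenever \(\bar a\) is. Moreover, \(e^*\) is \(k\)-exposed, because its \(k\)-gap lies in \(S^*=S'_k(e^*)\).

Now apply the construction to \((e,1)\), then to \((e^*,2)\), and so on up to \(n\). The last copy of \(e\) is \(j\)-exposed for all \(j\leq n\), and it remains so under further applications. Do this for each edge of the original tree in turn.
\end{proof}

The third operation joins copies of a stage in a row. Call a vertex \(v\) of an \(n\)-stage \textit{admissible} if it is not the root and, for every \(j\leq n\), either \(v\in Z_j\) or \(b_j\) is constant on the edges of the \(j\)-gap containing \(v\). A vertex other than the root is admissible in each of the following cases:
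\begin{itemize}
\item it lies in \(Z_j\) for all \(j<n\), because \(b_n\) is constant on the whole tree;
\item it is an end of an edge that is \(j\)-exposed for all \(j\leq n\).
\end{itemize}

\begin{Lemma}\label{lem:chain}
Let \(v_1,\dots,v_N\) be admissible vertices of an \(n\)-stage \(T\). Take disjoint copies \(T^1,\dots,T^{2N+1}\) of \(T\). For \(1\leq i\leq N\), glue \(T^{2i-1}\) to \(T^{2i}\) at their copies of \(v_i\), and glue \(T^{2i}\) to \(T^{2i+1}\) at their roots. The resulting tree \(T'\) can be made an \((n+1)\)-stage, rooted at the root of \(T^1\), so that the natural map \(f:T'\to T\) is a refinement. For \(j\leq n\), the copy in \(T^{2N+1}\) of a \(j\)-exposed edge is \(j\)-exposed.
\end{Lemma}
\begin{proof}
Partition \(Y\) into clopen \(F_n\)-invariant sets \(A_1,\dots,A_{2N+1}\), each meeting every label. Give the copy of \(e\) in \(T^m\) the label \([e]\cap A_m\). For \(j\leq n\), let its \(j\)th shadow be the copy of \(S_j(e)\) in \(T^m\), and put \(Z'_j=f^{-1}(Z_j)\). Let every \((n+1)\)st shadow be all of \(T'\), let \(Z'_{n+1}\) consist of the root of \(T^1\), and put \(r_n=\diam T'\).

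Conditions (S1)--(S4) are immediate, as is (S5) for \(j=n+1\). Let \(j\leq n\). The roots of all the copies lie in \(Z'_j\). So a \(j\)-gap of \(T'\) is either one copy of a \(j\)-gap of \(T\), or the union of the copies in \(T^{2i-1}\) and \(T^{2i}\) of the gap containing \(v_i\). In the second case \(b'_j\) takes at most two values by admissibility. This proves (S5). Only the first case occurs in \(T^{2N+1}\), which proves the last assertion.
\end{proof}

\subsection{The Construction}
We define \(n\)-stages \(T_n\) with roots \(o_n\), and refinements \(f_n:T_{n+1}\to T_n\). They form a rooted system, and the set \(Z_j\) of the stage \(T_n\) is the set \(Z^n_j\) of that system. We also keep a vertex \(w_n\neq o_n\) lying in \(Z^n_j\) for all \(j<n\).

Let \(T_1=[0,1]\) be a single edge with label \(Y\), which is its own shadow. Put \(o_1=0\), \(w_1=1\) and \(r_0=1\). Given \(T_n\), proceed as follows.
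\begin{enumerate}
\item Apply Lemma~\ref{lem:hair}, and call the resulting clopen set \(H_n\). Then apply Lemma~\ref{lem:expose}. This gives an extension \(\widehat T\) of \(T_n\).
\item List the edges of \(T_n\) as \(e_2,\dots,e_N\). For each \(e_i\), choose an edge of \(\widehat T\) over it that is \(j\)-exposed for all \(j\leq n\), and let \(v_i\neq o_n\) be an end of this edge. Put \(v_1=w_n\). Apply Lemma~\ref{lem:chain} to \(\widehat T\) and \(v_1,\dots,v_N\). Let \(w_{n+1}\) be the root of the last copy.
\item Cut every edge in half, giving both halves its shadows. Divide its label between the halves by the set \(B_n\) if this gives two nonempty pieces, and otherwise by the first \(B_k\) that does. The result is \(T_{n+1}\).
\end{enumerate}
The last step leaves gaps, shadows and the labels of shadows unchanged. So it is a refinement, and halves of \(j\)-exposed edges are \(j\)-exposed.

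Write \(D^n_j(y)\) for the set \(D_j(y)\) of the stage \(T_n\). Let \(O_n\) be the union of the labels of those edges of \(T_{n+1}\) that are \(j\)-exposed for all \(j\leq n\). The construction has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item The edges of \(T_n\) have length \(2^{1-n}\). Every label of \(T_{n+1}\) is contained in \(B_n\) or disjoint from it. Hence, for each \(m\), the labels of the stages \(T_n\), \(n\geq m\), form a base of \(Y\).
\item The arc \([o_{n+1},w_{n+1}]\) passes through all the gluing points. So its image meets every edge of \(T_n\), and its length is at least \(2d(o_n,w_n)\).
\item An arc from \(o_{n+1}\) to another point of \(Z^{n+1}_n\) leaves the first copy of \(\widehat T\) through the copy of \(w_n\). So its image contains \([o_n,w_n]\).
\item The clopen sets \(H_n\) and \(O_n\) meet every label of \(T_n\).
\item If \(j\leq n\) and \(z\in H_n\cap D^{n+1}_j(y)\), then \(g_j(z)|n=g_j(y)|n\).
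\end{enumerate}
Here (P4) for \(O_n\) uses the last assertion of Lemma~\ref{lem:chain}, and (P5) follows from Lemma~\ref{lem:hair} and \eqref{eq:decrease}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove (2) under the assumption \((*)\). Let \(X\) be the inverse limit of the trees \(T_n\). In Proposition~\ref{prop:criterion}, condition (a) follows from (P2), and (b) follows from \eqref{eq:bounds}. Condition (c), with \(\varepsilon_n=2^{2-n}\), follows from (P1)--(P3). Thus \(X\) is an indecomposable tree-like continuum, its proper subcontinua are arcwise connected, and \(\Eco_X=E^A_X=\{\rho<\infty\}\).

\smallskip\noindent\textit{The homeomorphism.} For \(y\in Y\), let \(e_n(y)\) be the edge of \(T_n\) whose label contains \(y\). Then \(f_n(e_{n+1}(y))\subset e_n(y)\). By compactness there is \(\varphi(y)\in X\) with \(\varphi(y)_n\in e_n(y)\) for all \(n\). The bonding maps are \(1\)-Lipschitz and the edge lengths tend to zero, so this point is unique and \(\varphi:Y\to X\) is continuous. Since all labels are nonempty, Lemma~\ref{lem:dense} shows that \(\varphi(Y)\) is dense in \(X\).

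The set \(U_m=\{y:\varphi(y)_m\text{ is not a vertex of }T_m\}\) is open. To see that it is dense, let \(e\) be an edge of \(T_n\) with \(n\geq m\). By density of \(\varphi(Y)\), there is \(y\) with \(\varphi(y)_n\in e^\circ\). Then \(y\in[e]\). Also \(y\in U_m\), because \(f^n_m\) maps \(e^\circ\) into the interior of an edge. So \(U_m\) is dense by (P1).

On the dense \(G_\delta\) set \(Y_0=\bigcap_mU_m\) we have, for every edge \(e\) of every \(T_n\),
\begin{equation}\label{eq:edge}
y\in[e]\iff\varphi(y)_n\in e^\circ .
\end{equation}
The labels form a base, so \(\varphi|_{Y_0}\) is a topological embedding. Its image is dense and completely metrizable, and is therefore a dense \(G_\delta\) subset of \(X\).

Let \(Y'\) consist of the points \(y\in Y_0\) which belong to infinitely many \(H_n\) and to infinitely many \(O_n\), and for which \(\varphi(y)\) is outside the composant of \(o\). By (P1), (P4) and the fact that this composant is a meager \(F_\sigma\) set, \(Y'\) is a dense \(G_\delta\) subset of \(Y\). Hence \(\varphi(Y')\) is a dense \(G_\delta\) subset of \(X\). We show that \(\varphi|_{Y'}\) is an isomorphism of the two relations.

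\smallskip\noindent\textit{Equivalent points go to the same composant.} Suppose that \(y\mathrel{F_j}z\). For \(n\geq j\), condition (S2) gives \(z\in[S_j(e_n(y))]\), so \(e_n(z)\subset S_j(e_n(y))\). By \eqref{eq:bounds},
\[
\rho(\varphi(y),\varphi(z))\leq2R_j<\infty .
\]

\smallskip\noindent\textit{The converse.} Let \(y,z\in Y'\), and let \(K\) be a proper subcontinuum containing \(\varphi(y)\) and \(\varphi(z)\). Then \(o\notin K\), so \(o_j\notin K_j\) for some \(j\). For every \(n\geq j\), the connected set \(K_n\) lies in one \(j\)-gap. By \eqref{eq:edge}, both \(e_n(y)\) and \(e_n(z)\) are edges of that gap.

Whenever \(n\geq j\) and \(y\in O_n\), the edge \(e_{n+1}(y)\) is \(j\)-exposed, and hence \(z\in D^{n+1}_j(y)\). This happens for infinitely many \(n\). Since these sets decrease by \eqref{eq:decrease}, we have \(z\in D^{n+1}_j(y)\) for \textit{all} \(n\geq j\). Now \(z\in H_n\) for infinitely many \(n\), so (P5) gives \(g_j(y)=g_j(z)\). Thus \(y\mathrel Fz\).
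\end{proof}

\begin{Corollary}
Each of the following is generically isomorphic to the composant relation of an indecomposable tree-like continuum:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item every countable Borel equivalence relation on a nonempty perfect Polish space;
\item the continuum-connection relation \(E^C_Z\) of a nonempty locally compact Polish space \(Z\), provided that its classes are meager.
\end{enumerate}
\end{Corollary}
\begin{proof}
A countable Borel equivalence relation on a Polish space is hyperfinite on a comeager Borel set \cite[Theorem 12.1]{KM}. For locally compact Polish \(Z\), we have \(E^C_Z\leq_BE_1\) by \cite[Section 4]{HUV}. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{Remark*}
The space \(\R^3\) in Theorem~\ref{thm:main}(2) cannot be replaced by the plane. Every comeager subset of \((2^\N)^\N\) contains a product of Cantor sets. So for \(F=E_1\), any continuum as in (2) satisfies \(E_1\leq_BE^A_X\). For planar \(X\) we have \(E^A_X\leq_BE_0\) by \cite[Section 3]{HUV}, whereas \(E_1\not\leq_BE_0\).
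\end{Remark*}

\section{Generic Ergodicity}
We turn to the continua for which Kuratowski's law does hold. A continuum \(X\) has the \textit{property of Kelley} if, whenever \(x_n\to x\in K\in\mathcal C(X)\), there are \(K_n\in\mathcal C(X)\) with \(x_n\in K_n\) and \(K_n\to K\). Homogeneous continua and hereditarily indecomposable continua have this property, and it passes to open images \cite{Wardle}. In particular, it holds for solenoids, the Knaster continuum and the pseudo-arc. The following short argument covers these classical examples at once.

\begin{Proposition}\label{prop:kelley}
If an indecomposable continuum \(X\) has the property of Kelley, then \(\Eco_X\) is generically ergodic.
\end{Proposition}
\begin{proof}
Consider the compact space \(P=\{(x,y,K)\in X^2\times\mathcal C(X):x,y\in K\}\). Given \((x,y,K)\in P\) and \(x_n\to x\), choose continua \(K_n\ni x_n\) converging to \(K\), and then points \(y_n\in K_n\) converging to \(y\). This shows that the first projection \(P\to X\) is open, and by symmetry so is the second. Preimages of meager sets under these projections are therefore meager.

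Suppose that a union of composants \(A\) is comeager in a nonempty open set \(U\) and meager in a nonempty open set \(V\). The set
\[
\{(x,y,K)\in P:x\in U,\ y\in V,\ K\neq X\}
\]
is open, and it is nonempty because composants are dense. By the Baire category theorem it contains a triple with \(x\in A\) and \(y\notin A\). But \(x\) and \(y\) lie in the same composant, a contradiction.
\end{proof}

In contrast, no Borel condition on a continuum is both necessary and sufficient.

\begin{Theorem}\label{thm:nonborel}
Let \(Q\) be the Hilbert cube. No Borel set \(\mathcal B\subset\mathcal C(Q)\) has the property that an indecomposable tree-like continuum \(X\subset Q\) belongs to \(\mathcal B\) exactly when \(\Eco_X\) is generically ergodic.
\end{Theorem}
\begin{proof}
The set of pairs \(M=(M_0,M_1)\) of isomorphic graphs on \(\N\) is not Borel \cite{FS}. We construct a Borel map \(M\mapsto X^M\), whose values are indecomposable tree-like continua, such that \(\Eco_{X^M}\) is generically ergodic exactly when \(M_0\cong M_1\).

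Let \(S_\infty\) be the group of permutations of \(\N\), and put \(Y=2\times(S_\infty\times2)^\N\). Define
\[
g^M_j\bigl(i,(\sigma_k,t_k)_{k\in\N}\bigr)=(\sigma_k\cdot M_i,\ t_k)_{k\geq j},
\]
where the right-hand side is coded as a point of \(2^\N\) in a fixed way. These maps are jointly continuous in \(M\) and the point of \(Y\). Their kernels increase, and the coordinates \(t_k\) make their fibres nowhere dense. So \((*)\) holds for the union \(F^M\) of the kernels.

On each of the two halves \(\{i\}\times(S_\infty\times2)^\N\), an \(F^M\)-invariant set is a tail set. If it has the Baire property, it is therefore meager or comeager in each half \cite[Theorem 8.47]{Kechris}. If \(M_0\not\cong M_1\), both halves are invariant. If \(M_1=\tau\cdot M_0\), then
\[
\bigl(1,(\sigma_k,t_k)_k\bigr)\mapsto\bigl(0,(\sigma_k\tau,t_k)_k\bigr)
\]
is a homeomorphism between the halves which keeps each point in its class. Hence \(F^M\) is generically ergodic if and only if \(M_0\cong M_1\). By Lemma~\ref{lem:invariance}, the same holds for the composant relation of the continuum \(X^M\) built from the maps \(g^M_j\) in the previous section.

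It remains to make that construction Borel in \(M\). Every label is a finite Boolean combination of sets \(B_k\) and sets \((g^M_j)^{-1}(W)\), with \(W\subset2^\N\) clopen. There are countably many formal expressions of this kind. By joint continuity, each of them defines a nonempty set for an open set of parameters \(M\). Every step of the construction makes a choice from a countable list. Whether a choice is permitted, and which tree it produces, depend only on the earlier choices and on which of finitely many such expressions define nonempty sets. Always take the first permitted choice. Then the finite combinatorial description of \(T_1,\dots,T_n\) and their bonding maps is a Borel function of \(M\) with countably many values.

Fix an embedding in \([0,1]^2\) for each of the countably many trees, and identify \(Q\) with the countable power of this square. The compact set
\[
\{x\in Q:x_n\in T_n\text{ and }x_k=f^n_k(x_n)\text{ for }k<n\}
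\]
depends only on that description, so it is a Borel function of \(M\). These sets decrease to \(X^M\) and hence converge to it in the Hausdorff metric. Thus \(M\mapsto X^M\) is Borel.
\end{proof}

\section{Questions}
The obstruction to a planar version of Theorem~\ref{thm:main}(2) comes from requiring the composants to be arc components. It does not apply to composants in general, since the composant relation of the pseudo-arc is Borel bireducible with \(E_1\) \cite{Sol}. Our construction uses branching in an essential way and does not decide the following.

\begin{Question}
Is every hypersmooth equivalence relation with meager classes generically isomorphic to the composant relation of an indecomposable plane continuum? Can the continuum be chainable?
\end{Question}

A sufficiently uniform positive answer would give a negative answer to the next question.

\begin{Question}
Do the indecomposable plane continua with a generically ergodic composant relation form a Borel subset of \(\mathcal C(\R^2)\)?
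\end{Question}

\end{document}
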